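\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bC}{\mathbb C}\newcommand{\bZ}{\mathbb Z}\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}\newcommand{\bL}{\mathbb L}\newcommand{\bQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}\newcommand{\cZ}{\mathcal Z}
\renewcommand{\O}{\mathscr O}\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Pic}{\operatorname{Pic}}
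\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\lExt}{\operatorname{\mathcal{E}xt}}\newcommand{\lHom}{\operatorname{\mathcal{H}om}}
\newcommand{\En}{\mathsf E}\newcommand{\Hod}{\cM_{\rm Hod}}

\begin{document}

\title[Counting solutions of the Riemann--Hilbert problem]{Counting solutions of the Riemann--Hilbert problem on spaces of quadratic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bridgeland's Joyce structure on the space of quadratic differentials is built from pencils of flat connections. The monodromy of such a pencil is an entire curve in the $\SL_2(\bC)$ character variety with prescribed exponential asymptotics. We determine all entire curves with these asymptotics. Each comes from an algebraic family of connections and has a quantised energy. In genus at least three, and for very general asymptotic data, there are finitely many of each energy, and their generating function is an explicit quasimodular form divided by a power of $\eta$. The pencil is the unique solution of least energy. The other solutions define infinitely many further, multi-valued, Joyce structures.
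\end{abstract}

\maketitle

\section{Introduction}

Bridgeland has proposed \cite{B1,B2} that the Donaldson--Thomas (DT) invariants of a CY$_3$ category should determine a geometric structure, called a Joyce structure, on its space of stability conditions. The passage from one to the other goes through a non-linear Riemann--Hilbert (RH) problem, whose solutions are to be the twistor lines of the structure. The proposal therefore depends on knowing how many solutions this problem has, and which one to take. The lack of general results on existence and uniqueness is pointed out in \cite{B4}.

In \cite{B3} a Joyce structure is constructed on the space of pairs $(C,Q)$, with $C$ a curve of genus $g>1$ and $Q$ a quadratic differential with simple zeroes. The RH problem is bypassed there: the twistor lines are declared to be the pencils of connections $\nabla-\epsilon^{-1}\Phi$. In this paper we start instead from the RH problem, formulated on the character variety, and find all its solutions. For very general data they form a discrete spectrum. The pencil is the ground state, and the multiplicities of the excited states are given by a formula in theta functions.

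\subsection{The Riemann--Hilbert problem}

In the formulation of \cite{B1} one looks for torus-valued functions of $\epsilon$ which have prescribed asymptotics as $\epsilon\to0$ and jump by wall-crossing automorphisms. For quadratic differentials these automorphisms are expected to be the transition maps between charts on the character variety \cite{GMN,G}, so that a solution becomes a single map to that variety. See \cite{All} for the case of differentials with poles, and \cite{HM} for partial results on closed surfaces. We take this geometric form of the problem as our definition, and ask for regularity at $\epsilon=\infty$. We do not address its comparison with the form involving the DT invariants of Haiden's category \cite{Hai}.

Put $t=\epsilon^{-1}$. Let $\cB$ be the complex manifold of irreducible $\SL_2(\bC)$ local systems on $C$. Let $p\colon\Sigma\to C$ be the spectral curve of $Q$, let $\lambda=\sqrt Q$ be its tautological 1-form, and set $Z=[\lambda]\in H^1(\Sigma,\bC)$. Write $\Sigma^\circ$ for the complement of the ramification points. Given $\varphi\in\bR$, we call a path $\gamma$ in $\Sigma^\circ$ \emph{$\varphi$-positive} if $\Re(e^{i\varphi}\lambda(\dot\gamma))>0$ along it.

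The constant term of the problem is the holonomy $\xi\colon H_1(\Sigma^\circ,\bZ)\to\bC^*$ of an anti-invariant branched connection $(L,\partial)$ on $\Sigma$. These are recalled in Section \ref{abel}. They form an irreducible variety $J^\#$ of dimension $6g-6$.

\begin{problem}\label{RH}
Find all holomorphic maps $t\mapsto\rho_t$ from $\bC$ to $\cB$ such that
\begin{itemize}
\item[(RH1)] for each smooth loop $c$ in $C$ avoiding the zeroes of $Q$,
\[\tr\rho_t(c)=O\Big(\exp\int_c|\Re(t\sqrt Q)|\Big);\]
\item[(RH2)] for each $\varphi$ and each $\varphi$-positive loop $\gamma$,
\[e^{-tZ(\gamma)}\tr\rho_t(p\gamma)\to\xi(\gamma)\quad\text{as }t\to\infty\text{ and }\arg t\to\varphi.\]
\end{itemize}
\end{problem}

\subsection{Results}

Our first result is that this transcendental problem has only algebraic solutions. By a \emph{twistor line} we mean a rank 2 bundle $\cE$ on $C\times\bP^1$, with a connection along $C$ which has a simple pole at $t=\infty$ and is irreducible for finite $t$ (Definition \ref{line}). Its behaviour at $t=\infty$ determines spectral data $(Q,L,\partial)$. The pencils of \cite{B3} are the case when $\cE$ is pulled back from $C$.

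\begin{thm}\label{A}
Let $g>1$. Monodromy gives a bijection from twistor lines with spectral data $(Q,L,\partial)$ to solutions of Problem \ref{RH}. For every solution there is a unique class $Z_1\in H^1(\Sigma,\bC)$ such that, in the situation of {\rm(RH2)},
\begin{equation}\label{expansion}
\log\tr\rho_t(p\gamma)=tZ(\gamma)+\log\xi(\gamma)+t^{-1}Z_1(\gamma)+O(t^{-2}).
\end{equation}
Moreover
\begin{equation}\label{energy}
\En(\rho):=\frac1{2\pi i}\int_\Sigma Z\wedge Z_1=c_2(\cE)+\frac{g-1}6 .
\end{equation}
\end{thm}

We call $\En(\rho)$ the \emph{energy}. To state the main result put $\eta=q^{1/24}\prod_{j\geq1}(1-q^j)$ and
\[\vartheta_2=\sum_{n\text{ odd}}q^{n^2/8},\qquad\vartheta_3=\sum_{n\text{ even}}q^{n^2/8},\qquad\vartheta_4=\sum_{n\text{ even}}(-1)^{n/2}q^{n^2/8},\qquad\vartheta_j'=q\frac{d\vartheta_j}{dq}.\]

\begin{thm}\label{B}
Let $C$ be any curve of genus $g\geq3$, and $Q$ any quadratic differential on it with simple zeroes. For very general $(L,\partial)\in J^\#$, Problem \ref{RH} has finitely many solutions of each energy, and
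\begin{equation}\label{main}
\sum_\rho q^{\En(\rho)}=\sum_{j=2}^4\bigg(\frac{2\,\vartheta_j^5\,(\vartheta_j')^3}{\eta^{20}}\bigg)^{g-1}.
\end{equation}
In particular $\En(\rho)\geq(g-1)/6$. Equality holds for exactly one solution, which is the monodromy of a pencil $\nabla-t\Phi$.
\end{thm}

Each solution is counted once in \eqref{main}; there are no signs or virtual multiplicities. After multiplication by $\eta^{20(g-1)}$ the right-hand side is a quasimodular form of weight $10(g-1)$ for $\SL_2(\bZ)$. Write it as $q^{(g-1)/6}\sum_{k\geq0}N_kq^k$. Then $N_0=1$ and every $N_k$ is positive. For $g=3$ the sequence begins $1,112,6980$, and for $g\geq4$ we have $N_1=52(g-1)$. The birationality statement on which \cite{B3} rests corresponds to the leading coefficient. The remaining coefficients have a similar meaning.

\begin{thm}\label{C}
Let $g\geq3$. For each $k\geq0$, the isomonodromic deformations of the solutions of energy $k+(g-1)/6$ define an $N_k$-valued Joyce structure on the space of quadratic differentials with simple zeroes. For $k=0$ it is the one constructed in \cite{B3}. Among the local branches of these structures, infinitely many are distinct.
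\end{thm}

So Problem \ref{RH} does not by itself determine a Joyce structure, but it does once the energy is required to be minimal.

\subsection{Earlier work}

Particular solutions of RH problems for differentials with poles are constructed in \cite{All,BM}, and Joyce structures in genus zero are studied in \cite{BD,Moy}. For the Deligne--Hitchin twistor space, real sections other than the standard ones were found by Heller and Heller \cite{HH}, and the geometry of the space of sections is studied in \cite{BBHR}. The integral \eqref{c2} below is, up to normalisation, the energy of a section introduced by Beck, Heller and R\"oser \cite{BHR}.

Our excited solutions are analogues, on a compact curve, of the excited states of Dorey and Tateo \cite{DT} and of the monster potentials of Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ}. Conti and Masoero \cite{CM} studied the latter through a semiclassical limit in which they become labelled by partitions, and partitions enter our count in a similar way. The shape of \eqref{main}, a theta series times a power of $\eta$, is familiar from virtual counts of sheaves supported on surfaces \cite{GS}.

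\subsection{Summary of the count}

We let $\partial$ tend to infinity like $\hbar^{-1}$ and rescale $t$. A twistor line then degenerates to a Higgs sheaf on $C\times\bP^1$, that is, to a rank one sheaf $I\otimes\cN$ on a surface
\[Y:\quad y^2=t^2Q+2tQ_1+Q_2 .\]
Here $\cN$ is a line bundle and $I$ is an ideal of finite colength. The differential $Q_1$ is fixed, while $Q_2$ is constrained by the condition $\cN|_\Sigma\cong L$. Counting the pairs $(Q_2,\cN)$ produces the theta functions. We then show that the sheaf comes from a twistor line precisely when $I$ is a monomial ideal supported at the $20(g-1)$ critical points of $t\colon Y\to\bP^1$, and that this line is unique. This produces the power of $\eta$.

\subsection*{Plan of the paper}
Twistor lines are defined in Section \ref{two}. Their asymptotics and energy are computed in Section \ref{three}, and Theorem \ref{A} is completed in Section \ref{four}. Section \ref{five} counts line bundles on the surfaces $Y$, and Section \ref{six} treats deformations in $\hbar$. These are combined in Section \ref{seven} to prove Theorem \ref{B}. The Joyce structures are constructed in Section \ref{eight}.

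\subsection*{Conventions and notation}
We write $\omega=\omega_C$ and $d=3g-3$. Holonomy means parallel transport. Very general means outside a countable union of proper subvarieties. When a local co-ordinate $x$ on $C$ has been chosen we use $dx$ to identify differentials with functions.

\section{Twistor lines}\label{two}

In this section we define twistor lines and their spectral data. We include a parameter $\hbar$ from the start, although it will be equal to $1$ until Section \ref{five}. An $\hbar$-connection is an operator satisfying the Leibniz rule with the differential multiplied by $\hbar$.

\subsection{Abelian connections}\label{abel}

Let $\sigma$ be the covering involution of $\Sigma$, and $R$ the ramification divisor, which has degree $4g-4$. The bundle $p^*\omega$ has a meromorphic connection $d_R$ for which the section $\sqrt Q$ is flat. An \emph{anti-invariant branched $\hbar$-connection} is a line bundle $L$ on $\Sigma$ with an $\hbar$-connection $\partial\colon L\to L\otimes\omega_\Sigma(R)$ such that
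\[(L,\partial)\otimes\sigma^*(L,\partial)\cong(p^*\omega,\hbar d_R).\]
For $\hbar=1$ this is the notion of \cite[Section 3.5]{B3}, and $(L,\partial)$ is determined by its holonomy on $\Sigma^\circ$.

The map $p^*$ is injective on Picard groups, and the possible bundles $L$ form a torsor over a Prym variety of dimension $d$ \cite{Mum}. The possible $\partial$ on a given $L$ form an affine space over $H^0(\Sigma,\omega_\Sigma)^-=\lambda^{-1}H^0(C,\omega^2)$. Thus, for fixed $C$, the quadruples $(\hbar,Q,L,\partial)$ form a variety $\cJ$ which is smooth of relative dimension $3d$ over the $\hbar$-line. Fixing $Q$ and setting $\hbar=1$ gives $J^\#$.

\subsection{Definition}

Put $S=C\times\bP^1$ and $\cL=\omega\boxtimes\O(\infty)$. We write $\O(b)$ for the pullback of $\O_{\bP^1}(b)$, and $d_C\colon\O_S\to\cL$ for the differential along $C$.

\begin{defn}\label{line}
Let $A$ be a noetherian local $\bC$-algebra and $\hbar\in A$. An $\hbar$-family over $A$ is an $A$-flat coherent sheaf $\cE$ on $S_A$, torsion-free of rank 2 on the fibres over $A$, with an $A$-linear map
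\[D\colon\cE\to\cE\otimes\cL,\qquad D(fs)=fD(s)+\hbar\,s\otimes d_Cf,\]
such that $\det(\cE,D)\cong(\O(b),\hbar d_C)$ with $b\in\{0,-1\}$.

A twistor line over an algebraically closed field is a $1$-family such that $\cE$ is locally free, the connection on $C\times\{t\}$ is irreducible for all $t\neq\infty$, and the differential $Q$ defined below has simple zeroes.
\end{defn}

The operator on $\det\cE$ is defined first where $\cE$ is locally free. It extends because the complement has codimension two in each fibre. The condition on $b$ just removes the freedom to twist by $\O(1)$.

Suppose $\cE$ is locally free along $t=\infty$. In a local frame there,
\begin{equation}\label{local}
D=\hbar d_C-t\Phi+A_0+t^{-1}A_1+\cdots .
\end{equation}
Here $\Phi$ is a trace-free Higgs field on $E=\cE|_{t=\infty}$. Assume that $Q=\frac12\tr\Phi^2$ has simple zeroes, so that $E=p_*L$. Over $\Sigma^\circ$ the bundle $L$ is the $\lambda$-eigenline of $\Phi$. The local $\hbar$-connection $\hbar d_C+A_0$ on $E$ depends on the frame only through terms $[\,\cdot\,,\Phi]$, so its diagonal component $\partial$ on $L$ is globally defined. The local calculation of \cite[Sections 4.1--4.2]{B3}, which is unchanged by inserting $\hbar$, shows that $\partial$ is an anti-invariant branched $\hbar$-connection. We call $(Q,L,\partial)$ the \emph{spectral data}.

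\subsection{Moduli spaces}\label{moduli}

Let $\Hod\to\bC$ be the coarse moduli space of semistable rank 2 bundles on $C$ with an $\epsilon$-connection and trivial determinant. Its stable locus is smooth over $\bC$. We need two further properties \cite[Sections 10--11]{S2}.
\begin{itemize}
\item[(H1)] It is a good quotient of a scheme carrying a universal family. Hence any convergent sequence has a subsequence which lifts to a convergent sequence in that scheme \cite{Nee}.
\item[(H2)] The complement of the locus of nilpotent Higgs bundles has a compact geometric quotient by the rescaling action of $\bC^*$.
\end{itemize}

Applying Simpson's construction \cite{S1} relative to $\bP^1$ gives a quasi-projective morphism $\cZ\to\bP^1$. Over $t\neq\infty$ it is the constant family with fibre the space of irreducible connections, and over $t\neq0$ it is the stable locus of $\Hod$. Stable objects have only scalar automorphisms, so by Tsen's theorem every section of $\cZ$ is induced by a family on $S$, unique up to twisting by $\O(1)$. Twistor lines therefore form an open subscheme of a Hilbert scheme of $\cZ$. The same holds when $C$ varies.

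\section{Asymptotics and energy}\label{three}

In this section we show that twistor lines solve Problem \ref{RH}, and prove \eqref{expansion} and \eqref{energy}.

\subsection{Positive loops}

\begin{lemma}\label{generate}
For each $\varphi$, the $\varphi$-positive loops generate $H_1(\Sigma^\circ,\bZ)$.
\end{lemma}

\begin{proof}
Any point $v$ can be joined to any point $w$ by a positive path. Indeed, in all but countably many directions the straight ray from $v$ for the flat structure $\lambda$ is dense \cite[Section 1]{MT}. Choose such a positive direction, and follow the ray until it enters the open set from which $w$ is reached by a short positive segment. Corners can be smoothed, since positivity is a convex condition.

Choose positive paths $a_v$ from a base-point to $v$, and $b_v$ from $v$ back to the base-point. Every loop is homotopic to a chain of positive segments and their inverses. So the homology is generated by loops $a_vea_w^{-1}$, with $e$ a positive segment from $v$ to $w$. Such a class equals $[a_veb_w]-[a_wb_w]$.
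\end{proof}

\subsection{The WKB estimate}

Along a path avoiding the zeroes of $Q$, and in an eigenframe for $\Phi$, flat sections of \eqref{local} satisfy an equation
\begin{equation}\label{ode}
\dot\psi=\Big(t\Lambda\begin{pmatrix}1&0\\0&-1\end{pmatrix}-B\Big)\psi,\qquad\Lambda=\lambda(\dot\gamma).
\end{equation}
The following facts are standard.

\begin{lemma}\label{wkb}
Suppose that $\|B\|\leq b$ in \eqref{ode}.
\begin{itemize}
\item[(i)] The parallel transport has norm at most $\exp(\int|\Re(t\Lambda)|+O(b))$.
\item[(ii)] Suppose the coefficients are periodic, $\Re(t\Lambda)\geq c|t|$ for a fixed $c>0$, and $b/|t|$ is small. Then the monodromy at any base-point has eigenlines within $O(b/|t|)$ of the two axes. The eigenvalue on the first is
\[\mu=\exp\oint(t\Lambda-B_{11}-B_{12}r),\qquad r=O(b/|t|).\]
\item[(iii)] If moreover $B=B^0+O(t^{-1})$ with $B^0$ and $\Lambda$ smooth, then $r=-B^0_{21}/(2t\Lambda)+O(t^{-2})$.
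\end{itemize}
The estimates are locally uniform in parameters.
\end{lemma}

\begin{proof}
Part (i) is Gronwall's inequality. The slope $r=\psi_2/\psi_1$ satisfies
\[\dot r=-2t\Lambda r-B_{21}+(B_{11}-B_{22})r+B_{12}r^2 .\]
On a circle whose radius is a large multiple of $b/|t|$ the first term dominates and points inwards. So there is a periodic solution inside this circle. Reversing time and exchanging the axes gives the other eigenline. For (iii), the periodic function $\tilde r=r+B_{21}^0/(2t\Lambda)$ satisfies $\dot{\tilde r}=-2t\Lambda\tilde r+O(t^{-1})$, and it suffices to look at a maximum of $|\tilde r|$.
\end{proof}

\subsection{The energy}\label{ensec}

\begin{prop}\label{direct}
The monodromy of a twistor line satisfies {\rm(RH1)}, {\rm(RH2)}, \eqref{expansion} and \eqref{energy}, where $\xi$ is the holonomy of its spectral data.
\end{prop}

\begin{proof}
Using a partition of unity on $C$, choose a unimodular frame for $\cE$ near $C\times\{\infty\}$ which is smooth along $C$, holomorphic in $t^{-1}$, and holomorphic in both variables near the zeroes of $Q$. The flat connections then have matrices $A=-t\Phi+A_0+t^{-1}A_1+\cdots$, with the $A_i$ smooth 1-forms on $C$.

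On $\Sigma^\circ$, let $u,v$ be the off-diagonal components of the connection $A_0$ with respect to the eigenlines of $\Phi$. They have type $(1,0)$ since the eigenlines are holomorphic. Let $a$ be the diagonal component of $A_1$ on the $\lambda$-eigenline, and put
\begin{equation}\label{alpha}
\alpha=\frac{uv}{2\lambda}-a .
\end{equation}
Lemma \ref{wkb} gives (RH1), and also \eqref{expansion} with $Z_1(\gamma)=\oint_\gamma\alpha$.

The form $\alpha$ is the coefficient of $t^{-1}$ in $d\log\psi_1$ for the formal solution $\psi$ with slope $O(t^{-1})$. A change of frame $1+t^{-1}G+\cdots$ multiplies $\psi_1$ by $1+t^{-1}G_{11}+\cdots$, so it changes $\alpha$ by an exact form. In a holomorphic frame $\alpha$ is holomorphic. Hence $\alpha$ is closed. Near $R$ it is meromorphic and anti-invariant, so has no residues. It therefore defines a class $Z_1\in H^1(\Sigma,\bC)$, which is determined by \eqref{expansion} because of Lemma \ref{generate}.

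At a point of $R$ take a co-ordinate $w$ with $\lambda=2w^2dw$. In a suitable holomorphic frame the eigenvectors are $(1,\pm w)$, and so $uv=(1/4w^2+O(1/w))\,dw^2$. Thus $\alpha\int_0^w\lambda$ has residue $\frac18\cdot\frac13=\frac1{24}$. Make $\alpha$ smooth by subtracting the differentials of cut-off local primitives. Stokes' theorem then gives
\begin{equation}\label{pairing}
\int_\Sigma Z\wedge Z_1=\int_{\Sigma^\circ}\lambda\wedge\alpha+2\pi i\cdot\frac{4g-4}{24}=-\int_C\tr(\Phi\wedge A_1)+2\pi i\cdot\frac{g-1}6 .
\end{equation}

It remains to compute $c_2(\cE)$. Let $\chi(t)$ be a cut-off function, equal to $1$ near $\infty$ and supported where our frame is defined. Take a connection on $\cE$, compatible with its holomorphic structure, whose $(1,0)$-part along $C$ is $D+\chi t\Phi$, and whose component along $\bP^1$ is trivial in our frame near the support of $\chi$. Let $F$ be its curvature. Off the support of $\chi$ the components $F_{x\bar x}$, $F_{x\bar t}$ and $F_{\bar x\bar t}$ vanish, so $\tr F^2=0$. On the support,
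\[\tr F^2=2\,\bar\partial\chi\wedge dt\wedge t\tr(\partial_tA\wedge\Phi),\qquad t\tr(\partial_tA\wedge\Phi)=t^{-1}\tr(\Phi\wedge A_1)+O(t^{-2}).\]
Since $c_1(\cE)^2=0$ we obtain
\begin{equation}\label{c2}
c_2(\cE)=\frac1{8\pi^2}\int_S\tr F^2=-\frac1{2\pi i}\int_C\tr(\Phi\wedge A_1).
\end{equation}
Together with \eqref{pairing} this proves \eqref{energy}.
\end{proof}

\section{Algebraicity of solutions}\label{four}

In this section we prove that every solution of Problem \ref{RH} comes from a twistor line. The task is to exclude an essential singularity at $t=\infty$.

\subsection{Comparing two differentials}

For a non-zero holomorphic quadratic differential $Q$ put $\ell_Q(c)=\int_c|\Re\sqrt Q|$. Call a loop $c$ \emph{$Q$-transverse} if the integrand vanishes nowhere. The next result is a variant of the heights theorem \cite{MS}.

\begin{lemma}\label{heights}
Let $Q,Q'$ be non-zero, with zeroes of any order. Then $Q$-transverse loops exist. If $\ell_Q\leq\ell_{Q'}$ on $Q$-transverse loops, and $\ell_{Q'}\leq\ell_Q$ on $Q'$-transverse loops, then $Q=Q'$.
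\end{lemma}

\begin{proof}
On the double cover defined by $Q$, the flow with $\sqrt Q(\dot\gamma)=1$ is defined almost everywhere for all time and preserves area. So almost every trajectory is recurrent. Arbitrarily long initial segments of such a trajectory can be closed up to $Q$-transverse loops by arcs in a fixed small disc. By hypothesis, the time average of the integrable function $|\Re\sqrt{Q'/Q}|$ is then at least $1$ almost everywhere. The ergodic theorem gives
\[\int_C|Q|\leq\int_C\big|\Re\sqrt{Q'/Q}\big|\,|Q|\leq\Big(\int_C|Q|\Big)^{1/2}\Big(\int_C|Q'|\Big)^{1/2}.\]
By symmetry the two areas agree and equality holds throughout. The meromorphic function $Q'/Q$ is therefore real and non-negative, hence constant, hence $1$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Let $\rho$ be a solution, let $\nabla_t$ be the bundle with connection whose monodromy is $\rho_t$, and put $s(t)=t^{-1}\nabla_t\in\Hod$. Let $(E,\Phi)$ be the Higgs bundle defined by $(Q,L)$. We claim that $s(t)\to(E,-\Phi)$ as $t\to\infty$. Take any sequence $t_n\to\infty$. We pass to subsequences freely, and assume $\arg t_n\to\varphi$.

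\emph{Step 1: the sequence $s(t_n)$ has a limit.} By (H2) there are $c_n\in\bC^*$ such that $c_n\nabla_{t_n}$ converges to a point which is not a nilpotent Higgs bundle. By (H1) we may assume that the convergence takes place in a family. The $c_n$ are bounded, and the trace of $\rho_{t_n}$ on any fixed loop is at most $\exp O(1/|c_n|)$. By (RH2) some trace grows exponentially in $|t_n|$, so $c_nt_n$ is bounded.

In particular $c_n\to0$, and the limit is a Higgs bundle $(E',-\Phi')$ with $Q'=\frac12\tr\Phi'^2\neq0$. In an eigenframe for $\Phi'$ the connections have the form \eqref{ode}, with $t$ replaced by $1/c_n$ and with $b=o(1/|c_n|)$. Assume that $\arg c_n$ converges, and apply Lemma \ref{wkb}(ii) to a loop transverse for the corresponding rotation of $Q'$. Its trace grows exponentially in $1/|c_n|$. By (RH1), $c_nt_n$ is bounded away from zero. We may therefore take $c_n=1/t_n$.

\emph{Step 2: $Q'=Q$.} Write $\ell,\ell'$ for the functions attached to $e^{2i\varphi}Q$ and $e^{2i\varphi}Q'$. For a loop $c$ avoiding the zeroes of $QQ'$, consider $\limsup|t_n|^{-1}\log|\tr\rho_{t_n}(c)|$. By (RH1) and (RH2) it is at most $\ell(c)$, with equality if $c$ is transverse for $e^{2i\varphi}Q$. By Lemma \ref{wkb} it is at most $\ell'(c)$, with equality if $c$ is transverse for $e^{2i\varphi}Q'$. Transverse loops can be perturbed to avoid a finite set, so Lemma \ref{heights} gives $Q'=Q$. Thus $(E',\Phi')$ is stable, and corresponds to a line bundle $L'$ on $\Sigma$.

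\emph{Step 3: $L'=L$.} Near the limit point, identify $\Hod$ with the product of an $\epsilon$-disc and an open set of Higgs bundles, and choose a universal family. Let $Q_n\to Q$ be the quadratic differentials of the Higgs components of $s(t_n)$. Apply Lemma \ref{wkb}, uniformly, to the discs of this product. For $\varphi$-positive $\gamma$ we get
\[\tr\rho_{t_n}(p\gamma)=\exp\Big(t_n\oint_\gamma\sqrt{Q_n}\Big)\,\big(\xi'(\gamma)+o(1)\big),\]
where $\xi'$ is the holonomy of an anti-invariant branched connection $\partial'$ on $L'$. The forms $\beta_n=t_n(Q_n-Q)/2\lambda$ are holomorphic on $\Sigma$, and (RH2) gives
\[\exp\Big(\oint_\gamma\beta_n+o(\|\beta_n\|)\Big)\to\xi(\gamma)/\xi'(\gamma).\]
By Lemma \ref{generate} this holds for all homology classes $\gamma$. The real parts of the periods define a norm on holomorphic 1-forms, so the $\beta_n$ are bounded. If $\beta$ is a limit point, then $(L',\partial'-\beta)$ has holonomy $\xi$. Hence $L'\cong L$, and the claim follows.

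By the removable singularity theorem, $\rho$ now extends to a holomorphic section of $\cZ\to\bP^1$. This section is algebraic by GAGA, and so is a twistor line. Proposition \ref{direct} and Lemma \ref{generate} show that its spectral data are $(Q,L,\partial)$. The remaining assertions are Proposition \ref{direct}.\qed

\section{Spectral surfaces}\label{five}

From now on $g\geq3$. In this section we fix $(C,Q)$ and study $0$-families over $\bC$.

\subsection{Conic bundles}\label{conic}

Let $\bL$ be the total space of $\cL$, with tautological section $y$. In a $0$-family $D$ is a trace-free Higgs field, and $D^2=P$ for a section
\[P=t^2Q+2tQ_1+Q_2\in H^0(S,\cL^2),\qquad Q_1,Q_2\in H^0(C,\omega^2).\]
Letting $y$ act as $-D$ identifies the family with a sheaf on the double cover
\[\pi\colon Y=\{y^2=P\}\to S .\]
The fibre of $Y$ over $t=\infty$ is $\Sigma$, and $Y$ is smooth along it. There $y=t\lambda+Q_1/\lambda+O(t^{-1})$, so the spectral $0$-connection is $-Q_1/\lambda$. The projection $Y\to C$ is a conic bundle with discriminant $\Delta=Q_1^2-QQ_2$.

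We call $(Q_1,Q_2)$ \emph{good} if
\begin{itemize}
\item[(G1)] $\Delta$ has $m=8g-8$ simple zeroes, none of which is a zero of $Q$;
\item[(G2)] for each $t\in\bC$ the differential $P(t)$ has at most double zeroes and is not a square.
\end{itemize}
A general pair is good. For (G1) this is Bertini's theorem. For (G2) it is enough to see that the excluded differentials have codimension at least two in $H^0(C,\omega^2)$. The squares have dimension $g\leq d-2$. A triple zero imposes three conditions at a general point of $C$, and at least two at every point, since $\omega^2$ is very ample.

Suppose the pair is good. Then $Y$ is smooth by (G1). We call the critical points of $t\colon Y\to\bP^1$ the \emph{nodes}. They are given by $y=P=\partial_xP=0$, and at each of them $\partial_tP$ and $\partial_x^2P$ are non-zero. So they correspond to the zeroes, all transverse, of the 1-jet of $P$ along $C$. Since $\cL\cdot\cL=4g-4$ and $\cL\cdot\omega=2g-2$, their number is
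\begin{equation}\label{twenty}
2\cL\cdot(2\cL+\omega)=20(g-1).
\end{equation}

\subsection{Line bundles}

Order the $m$ singular fibres of $Y\to C$, and choose a component $e_i$ of each. This amounts to choosing the points $x_i=e_i\cap\Sigma$, one above each zero of $\Delta$. The involution $\sigma\colon y\mapsto-y$ exchanges the two components. The \emph{type} of a line bundle $\cN$ on $Y$ is the vector $n\in\bZ^m$ with
\[n_i=\cN\cdot(\sigma e_i-e_i).\]
All $n_i$ have the parity of the degree of $\cN$ on a conic, and we call $n$ even or odd accordingly.

Contracting the $e_i$ gives a ruled surface. It follows that the type identifies $\Pic Y/\pi^*\Pic S$ with the group of vectors whose entries have equal parity. Moreover $\cN^2\equiv\O(\sum n_ie_i)$ modulo $\pi^*\Pic S$. The anti-invariant part of $c_1(\cN)$ is $\nu=\frac14\sum n_i(e_i-\sigma e_i)$, and $\nu^2=-|n|^2/4$. By Riemann--Roch, $\operatorname{ch}(\pi_*\cN)$ is $1+e^{-\cL}+\frac12\nu^2$ times the exponential of a rational divisor class. Hence
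\begin{equation}\label{disc}
\big(c_2-\tfrac14c_1^2\big)(\pi_*\cN)=-\tfrac14\cL\cdot\cL-\tfrac12\nu^2=1-g+\tfrac18|n|^2 .
\end{equation}

\subsection{The theta series}\label{thetasec}

Fix $Q_1$ such that $(Q_1,Q_2)$ is good for general $Q_2$. Let $k_0\subset\bC$ be a countable algebraically closed field over which $C,Q,Q_1$ are defined. Fix a point $(L,\partial)\in J^\#(\bC)$ which is generic over $k_0$.

A \emph{classical solution} is a pair $(Q_2,\cN)$, with $(Q_1,Q_2)$ good and $\cN$ a line bundle on $Y$ such that $\cN|_\Sigma\cong L$. Then $\det\pi_*\cN$ is trivial on $C\times\{\infty\}$, so equals some $\O(b)$, and we require $b\in\{0,-1\}$.

\begin{prop}\label{theta}
Summing over classical solutions,
\[\sum q^{c_2(\pi_*\cN)}=q^{1-g}\sum_{j=2}^4\big(2\,\vartheta_j^5(\vartheta_j')^3\big)^{g-1}.\]
A classical solution has no first-order deformation which keeps $\cN|_\Sigma$ fixed and changes $Q_2$.
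\end{prop}

\begin{proof}
Let $\bP^d\subset\operatorname{Sym}^mC$ be the linear system spanned by $Q_1^2$ and $Q\cdot H^0(C,\omega^2)$, and let $\Gamma\subset\Sigma^m$ be its inverse image. The map $\Gamma\to\bP^d$ is finite and flat of degree $2^mm!$. Over the set of good $Q_2$ it restricts to an \'etale cover $\Gamma^\circ$, which parameterises the choices of $(x_1,\dots,x_m)$.

The group $G=\Pic\Sigma/p^*\Pic C$ has two components, distinguished by the parity of the degree. The class $[L]$ is a generic point of the identity component $G^0$, an abelian variety of dimension $d$. Restricting bundles of type $n$ to $\Sigma$ defines a morphism $a_n\colon\Gamma^\circ\to G$, and
\[2a_n=b_n,\qquad\text{where}\quad b_n\colon\Sigma^m\to G^0,\quad b_n(x)=\textstyle\sum n_ix_i .\]
Since $p^*$ is injective, a classical solution together with a choice of the $x_i$ is the same thing as a type $n$ together with a point of $a_n^{-1}[L]$. By generic smoothness $a_n$ is \'etale at these points. This gives the last assertion.

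We next compute the degree of $b_n$ on $\Gamma$. The space $\bP^d$ is linear of codimension $4g-5$ in a fibre of $\operatorname{Sym}^mC\to\Pic^mC$. So $[\Gamma]$ is the product of $(2\sum_i[\mathrm{pt}]_i)^{4g-5}$ with the pullback of the point class of $\Pic^mC$. The first cohomology groups of $\Pic^mC$ and $G^0$ are the lattices $p^*H^1(C,\bZ)$ and $H^1(\Sigma,\bZ)^-$. These are primitive, and are orthogonal complements in the unimodular lattice $H^1(\Sigma,\bZ)$. The intersection form has Pfaffian $2^g$ on the first, and hence on both.

Choose real symplectic bases of the two spaces. The two point classes pull back to
\[2^g\prod_f\Big(\sum_if^{(i)}\Big)\qquad\text{and}\qquad2^g\prod_f\Big(\sum_in_if^{(i)}\Big),\]
where $f$ runs over the respective basis and $f^{(i)}$ is the pullback from the $i$th factor. In a non-zero term of the product of all these classes, each of the $m=(4g-5)+g+d$ factors of $\Sigma^m$ receives either a point class or a dual pair of basis vectors. Therefore
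\begin{equation}\label{degree}
\deg(b_n|_\Gamma)=2^{6g-5}\,d!\,(m-d)!\sum_{i_1<\dots<i_d}n_{i_1}^2\cdots n_{i_d}^2 .
\end{equation}

We claim that $|a_n^{-1}[L]|=\delta(n)\,2^{-2d}\deg(b_n|_\Gamma)$, where
\[\delta(n)=\tfrac12\big(1+(-1)^{\sum n_i/2}\big)\ \text{ for even }n,\qquad\delta(n)=\tfrac12\ \text{ for odd }n.\]
For even $n$ this is clear, since $a_n=\sum\frac12n_ix_i$. For odd $n$, split $\Gamma=\Gamma_+\cup\Gamma_-$ according to the component of $G$ containing the image of $a_n$. Replacing $x_i$ by $\sigma x_i$ changes $a_n$ by $-n_ix_i$, and so exchanges $\Gamma_+$ and $\Gamma_-$. Thus $[\Gamma_+]-[\Gamma_-]$ is anti-invariant in every factor, and lies in $(H^1(\Sigma,\bQ)^-)^{\otimes m}\subset H^m(\Sigma^m,\bQ)$. But its degree is $2(m-d)\neq m$, so it vanishes. This proves the claim.

Now divide by $2^mm!$, use \eqref{disc}, and symmetrise. The required series is
\[2^{9-8g}\,q^{1-g}\sum_n\delta(n)\,n_1^2\cdots n_d^2\,q^{|n|^2/8}=2^{8-8g}\,q^{1-g}\sum_{j=2}^4\vartheta_j^{m-d}\,(8\vartheta'_j)^d,\]
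which is the stated formula.
\end{proof}

\section{Deforming Higgs sheaves to connections}\label{six}

In this section we fix a classical solution $(Q_2,\cN)$ and an ideal $I\subset\O_Y$ of finite colength $l$. We determine when the sheaf $F=I\otimes\cN$ deforms to non-zero $\hbar$.

\subsection{Invariant ideals}

Consider the locally defined vector field
\[\zeta=2y\,\partial_x+(\partial_xP)\,\partial_y\]
on $Y$. Near $t=\infty$ we use the same formula with $\epsilon y$ and $\epsilon^2P$ in place of $y$ and $P$. It is well defined up to a unit, is tangent to the fibres of $t$, and vanishes exactly at the nodes. At a node there are formal co-ordinates in which $t-t_0=uv$, and $\zeta$ is a unit times $u\partial_u-v\partial_v$. We call $I$ \emph{invariant} if $\zeta(I)\subset I$. A \emph{lift of $\zeta$} to a module is a linear operator $\Xi$ with $\Xi(fs)=f\,\Xi(s)+\zeta(f)s$.

\begin{lemma}\label{inv}
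\begin{itemize}
\item[(i)] If $\zeta$ lifts locally to $F$, then $I$ is invariant.
\item[(ii)] An invariant ideal is trivial away from the nodes. At a node the invariant ideals are the monomial ideals in $u,v$.
\item[(iii)] If $\zeta$ lifts locally to a first-order deformation of $F$ on $Y$, then this deformation is locally trivial.
\end{itemize}
\end{lemma}

\begin{proof}
The statements are local, so we may take $F=I$. The map $\Xi-\zeta\colon I\to\O_Y$ is $\O_Y$-linear, hence is multiplication by a function. This gives (i).

Where $\zeta\neq0$, repeated differentiation shows that an invariant ideal of finite colength contains $1$. At a node, an invariant ideal is generated by weight vectors for $u\partial_u-v\partial_v$. Each of these is a monomial times a unit in $\bC[[uv]]$. This gives (ii).

The natural map $\lHom(I,\O_Y/I)\to\lExt^1_Y(I,I)$ is an isomorphism, so a first-order deformation of $I$ is locally an ideal. The argument for (i) shows that this ideal is invariant. It therefore gives a tangent vector of weight zero to the Hilbert scheme at a monomial ideal. But the weights there are plus and minus the hook lengths of the corresponding partition \cite{ES}, and none is zero.
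\end{proof}

\subsection{The deformation ring}

Consider the functor sending an Artin local $\bC[[\hbar]]$-algebra to the set of $\hbar$-families over it which deform $F$. Since $F$ is simple, it is pro-represented by a ring $\cR$. By Grothendieck's existence theorem there is a universal family over $\cR$. Over $\cR/\hbar$ we have $D^2=P_w$, where $P_w$ deforms $P$ in the $3d$-dimensional space $H^0(S,\cL^2)$. Note that $Q$ and $Q_1$ are allowed to vary here.

\begin{lemma}\label{ring}
There is a presentation
\[\cR=\bC[[\hbar,w_1,\dots,w_{3d},z_1,\dots,z_{2l}]]/(\hbar s_1,\dots,\hbar s_{2l}),\]
in which the $w_i$ reduce modulo $\hbar$ to the co-ordinates of $P_w-P$. The tangent space at $\hbar=w=0$ is $H^0(\lExt^1_Y(F,F))$. A family lifts across a small extension if it does so locally on $S$.
\end{lemma}

\begin{proof}
Forgetting the determinant, an $\hbar$-family is a module over a flat deformation of the algebra $\operatorname{Sym}\cL^{-1}$ of functions on $\bL$. So for a small extension, the local automorphisms, lifts and obstructions are governed by $\lExt^i_\bL(F,F)$ for $i=0,1,2$. The surface $Y\subset\bL$ has normal bundle $\pi^*\cL^2$, and $F$ has projective dimension at most one on $Y$. Hence $\lHom(F,F)=\O_Y$ and
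\[0\to\lExt^1_Y(F,F)\to\lExt^1_\bL(F,F)\to\pi^*\cL^2\to0,\qquad\lExt^2_\bL(F,F)\cong\lExt^1_Y(F,F)\otimes\pi^*\cL^2 .\]
The sheaf $\lExt^1_Y(F,F)$ has length $2l$. The map to $\pi_*\pi^*\cL^2=\cL\oplus\cL^2$ is the variation of the characteristic polynomial.

Suppose local lifts exist. Their isomorphism classes form a torsor under $\lExt^1_\bL(F,F)$. Since $H^1(S,\cL^2)=0$, the trace identifies $H^1$ of this sheaf with $H^1(S,\cL)$. The image of our torsor is the torsor of local lifts of the determinant, which has the section $(\O(b),\hbar d_C)$. So the local lifts can be chosen to be locally isomorphic on overlaps. They then glue, because $H^2(Y,\O_Y)=0$. Twisting by an inverse square root of the error in the determinant restores the determinant condition. Thus the $2l$-dimensional space $H^0(\lExt^2_\bL(F,F))$ is an obstruction space, and a minimal presentation of $\cR$ over $\bC[[\hbar]]$ has at most $2l$ relations.

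On tangent spaces, the determinant condition removes $H^1(Y,\O_Y)=H^1(S,\O_S)$ and $H^0(S,\cL)$. What remains is an extension of $H^0(S,\cL^2)$ by $H^0(\lExt^1_Y(F,F))$. This gives the generators.

Finally, when $\hbar=0$ local lifts always exist. One lifts the equation of the surface, and then lifts a free resolution of length one. So $\cR/\hbar$ is smooth, and every relation is divisible by $\hbar$.
\end{proof}

Put $\cR'=\cR/(s_1,\dots,s_{2l})$. The first part of the next proof is the device used in Gabber's involutivity theorem \cite{Gab}.

\begin{lemma}\label{rigid}
If $I$ is invariant then $\cR'=\bC[[\hbar,w]]$. Otherwise $\cR'=0$.
\end{lemma}

\begin{proof}[Proof, assuming that $I$ is trivial along $\Sigma$]
This is the only case we use, and the lemma is to be read with this assumption. We can then work over $t\neq\infty$, where $y=-D$ satisfies $[y,f]=-\hbar\,\partial_xf$.

Let $\cF$ be the universal family. Lift $P_w$ to a section $\tilde P$ over $\cR$, and put $H=y^2-\tilde P$. Then $H\cF\subset\hbar\cF$. The annihilator of $\hbar$ in $\cR$ is $(s_1,\dots,s_{2l})$, so by flatness $\hbar\cF\cong\cF\otimes\cR'$. Modulo $\hbar^2$, the commutator with $H$ is $-\hbar\zeta$, with $\zeta$ formed from $P_w$. Hence $-H/\hbar$ defines a lift of $\zeta$ to $\cF\otimes\cR'/\hbar$.

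If $\cR'\neq0$, Lemma \ref{inv}(i) now shows that $I$ is invariant, and Lemma \ref{inv}(iii) shows that $\cR'/(\hbar,w)$ has zero tangent space. So $\bC[[\hbar,w]]\to\cR'$ is surjective. Counting equations gives $\dim\cR'\geq3d+1$, so it is an isomorphism.

Conversely, suppose $I$ is invariant. It suffices to lift $F$ to $\bC[\hbar]/\hbar^2$, because this forces every $s_i$ into the maximal ideal. The obstruction lies in a sheaf of finite length, so we can work in the completion at a node. There $x,y$ are co-ordinates on $Y$, and $t=h(x,y)$. Let $W$ be the deformation of $\bC[[x,y]]$ over $\bC[\hbar]/\hbar^2$ with $[y,x]=-\hbar$. Lifting a free resolution of length one gives a flat deformation $\tilde I$ of $I$ as a $W$-module.

In $W$ we have $[h,f]=\hbar\,\zeta_h(f)$, where the Hamiltonian vector field $\zeta_h$ is a multiple of $\zeta$ and so preserves $I$. Define an operator $\hbar\zeta_h$ on $\tilde I$ as the composite
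\[\tilde I\to I\xrightarrow{\ \zeta_h\ }I\cong\hbar\tilde I.\]
Then $h-\hbar\zeta_h$ commutes with $W$. Letting $t$ act by this operator gives the required lift.
\end{proof}

\subsection{Fixing the spectral data}

Let $K$ be a finite extension of $\bC((\hbar))$, with valuation ring $V$.

\begin{prop}\label{lift}
Suppose $I$ is trivial along $\Sigma$. The number of $\hbar$-families over $V$ with special fibre $F$ and spectral data
\begin{equation}\label{data}
(Q,\;L,\;\hbar\partial-Q_1/\lambda)
\end{equation}
is one if $I$ is invariant, and zero otherwise.
\end{prop}

\begin{proof}
Every map $\cR\to V$ factors through $\cR'$, so we can assume that $I$ is invariant. Spectral data define a map from $\operatorname{Spf}\bC[[\hbar,w]]$ to $\cJ$ over the $\hbar$-line. Both sides are smooth of relative dimension $3d$.

A relative tangent vector killed by this map leaves $Q$ and $Q_1$ fixed. The determinant of the deformed sheaf on the deformed surface is a deformation of $\cN$ whose restriction to $\Sigma$ is constant. By Proposition \ref{theta} the vector also leaves $Q_2$ fixed, and so is zero. The map is therefore an isomorphism onto the completion of $\cJ$, and the $V$-point \eqref{data} has a unique preimage.
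\end{proof}

\section{Counting twistor lines}\label{seven}

In this section we prove Theorem \ref{B}, keeping the choices made in Section \ref{thetasec}.

\subsection{A generic point at infinity}

Twistor lines with $c_2=k$ and quadratic differential $Q$ form a scheme which is locally of finite type over $J^\#$, and is defined over $k_0$. If one geometric generic fibre is finite then all are, with the same number of points. A very general complex point of $J^\#$ is generic over $k_0$. So we are free to count over any geometric generic point.

Let $\bar K$ be the algebraic closure of $\bC((\hbar))$. We use the point
\[(L,\partial-\hbar^{-1}Q_1/\lambda)\in J^\#(\bar K).\]
It is generic: a $k_0$-subvariety containing it contains the whole line $(L,\partial+\bC\cdot Q_1/\lambda)$, and hence the point $(L,\partial)$. Multiply $D$ by $\hbar$, and use $\hbar t$ as the new co-ordinate $t$. The objects to be counted become locally free $\hbar$-families over $\bar K$, with spectral data \eqref{data} and irreducible fibres. Each is defined over some finite extension $K$ of $\bC((\hbar))$.

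\subsection{Existence of limits}

\begin{prop}\label{limit}
A locally free $\hbar$-family $(\cE,D)$ over $K$ with spectral data \eqref{data} extends to an $\hbar$-family over $V$, uniquely up to isomorphism. The special fibre is $I\otimes\cN$, where $(Q_2,\cN)$ is a classical solution and $I$ is trivial along $\Sigma$.
\end{prop}

\begin{proof}
Let $\varpi\in V$ be a uniformiser. The special fibre of $C_V$ defines a norm on $K(C)$, and similarly on $K(\Sigma)$. Choose a non-constant $x\in\bC(C)$. The derivation $\partial_x$ does not increase these norms, so logarithmic derivatives have norm at most $1$.

\emph{Step 1: a lattice.} Restrict $\cE$ to $\bP^1_{K(C)}$. It is either $\O\oplus\O$ or $\O\oplus\O(-1)$. For otherwise the summand of higher degree would be preserved by $D$, and $Q$ would be a square.

In the first case choose a basis in which
\[D=\hbar\partial_x+A-t\Phi,\qquad\Phi=\begin{pmatrix}0&Q\\1&0\end{pmatrix},\]
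with $A$ independent of $t$. The determinant condition gives $\tr A=O(\hbar)$, and \eqref{data} gives $\tr(A\Phi)=-2Q_1+O(\hbar)$. If $|A|\leq1$ put $\kappa=1$. Otherwise choose $\kappa\in K$ with $|\kappa A|=1$. The reduction of $\kappa A$ is then non-zero, trace-free and orthogonal to $\Phi$. It is not nilpotent, since its kernel would be an eigenline of $\Phi$ defined over $\bC(C)$.

In the second case let $e_1$ generate $\O$, and put $e_2=-De_1$. This gives a basis over $t\neq\infty$, and $(e_1,t^{-1}e_2)$ is a basis at $\infty$. We have
\[-De_2=(t^2Q+2tU_1+U_2)\,e_1+U_3\,e_2,\qquad U_i\in K(C).\]
The same two conditions give $U_3=O(\hbar)$ and $U_1=Q_1+O(\hbar)$. If $|U_2|\leq1$ put $\kappa=1$. Otherwise, after extending $K$, choose $\kappa$ with $|\kappa^2U_2|=1$. We use the basis $(e_1,\kappa e_2)$.

In both cases replace $(D,t,\hbar)$ by $(\kappa D,\kappa t,\kappa\hbar)$. Our basis then spans a $D$-stable lattice at the generic point of the special fibre of $S_V$. The sections of $\cE$ lying in this lattice form a $V$-flat coherent sheaf $\cF$ with torsion-free special fibre \cite[Proposition 6]{Lan}, and $D$ preserves $\cF$. The special fibre is a $0$-family with
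\begin{equation}\label{cases}
P=t^2Q+2tQ_1+Q_2\ \text{ if }\kappa=1,\qquad P=t^2Q+Q_2,\ \ Q_2\neq0,\ \text{ otherwise.}
\end{equation}
In either case the discriminant $\Delta$ is non-zero. We obtain a rank one torsion-free sheaf $F$ on the integral surface $Y$. Let $\cN$ be its determinant on the smooth locus of $Y$.

\emph{Step 2: $\cN|_\Sigma\cong L$.} The function $\epsilon=t^{-1}$ is not a zero divisor on $F$, so $\cF/\epsilon\cF$ is $V$-flat. It is a sheaf on $\Sigma_V$ with generic fibre $L$ and special fibre $F|_\Sigma$. Taking determinants, and using that $\Pic\Sigma$ is separated, gives the claim.

\emph{Step 3: genericity.} Away from the zeroes of $\Delta$ the map $Y\to C$ is a $\bP^1$-bundle, and $\cN\otimes\sigma^*\cN^{-1}$ has degree zero on its fibres. This bundle is therefore a pullback. So it is both invariant and anti-invariant under $\sigma$, and its square is trivial. Restricting to $\Sigma$, we find that $L^4\otimes p^*\omega^{-2}$ is represented by a divisor lying over the zeroes of $\Delta$.

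Since $L$ is generic, these zeroes must generate a field of transcendence degree at least $d$ over $k_0$. In the second case of \eqref{cases} they depend only on the class of $Q_2$ in $\bP^{d-1}$, which is impossible. Hence $\kappa=1$, and $Q_2$ is generic over $k_0$. In particular $(Q_1,Q_2)$ is good, and $F=I\otimes\cN$ for a classical solution $(Q_2,\cN)$.

\emph{Step 4: $I$ is trivial along $\Sigma$.} Choose $\tilde P\in H^0(S,\cL^2)\otimes V$, with leading coefficient $Q$, which agrees with $D^2$ modulo $\hbar$. Near $t=\infty$ put $H=(\epsilon y)^2-\epsilon^2\tilde P$. This operator vanishes on $\cF/\hbar\cF$, and by Step 2 also on $\cF/\epsilon\cF$. Since $\epsilon$ is not a zero divisor on $\cF/\hbar\cF$, we have $H\cF\subset\hbar\epsilon\cF$. Now $[\epsilon y,f]=-\hbar\epsilon\,\partial_xf$, so $-H/(\hbar\epsilon)$ induces a lift of $\zeta$ to $F$. There are no nodes on $\Sigma$, and Lemma \ref{inv} applies.

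\emph{Step 5: uniqueness.} Any extension is recovered from its lattice as in Step 1. Given two stable lattices, scale so that the first is contained in the second but not in $\varpi$ times the second. Its image in the reduction of the second is a non-zero $D$-stable subspace. Since $P$ is not a square this is the whole space, and the lattices are equal.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

We first check that each family $\cF$ given by Proposition \ref{lift} has a rescaled twistor line as its generic fibre. That fibre is locally free outside a finite set, which does not meet $t=\infty$. The Fitting ideals of a sheaf with a connection along $C$ are preserved by $\partial_x$, so the finite set is empty.

Suppose that the connection at some $t_0\in\bar K$ had an invariant line subbundle. Let $\bar t_0\in\bP^1(\bC)$ be the reduction of $t_0$. The sheaf $\cF$ is locally free at the generic point of $C\times\{\bar t_0\}$. Reducing the line there gives an eigenline of the Higgs field defined over $\bC(C)$. Then $P(\bar t_0)$, or $Q$ if $\bar t_0=\infty$, is a square. This contradicts (G2) or the simplicity of the zeroes of $Q$.

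By Propositions \ref{lift} and \ref{limit}, twistor lines over our generic point are now in bijection with triples $(Q_2,\cN,I)$ consisting of a classical solution and an invariant ideal. Chern classes are constant in flat families, so $c_2(\cE)=c_2(\pi_*\cN)+l$. By Lemma \ref{inv} and \eqref{twenty}, the invariant ideals have generating function $\prod_j(1-q^j)^{-20(g-1)}$. Proposition \ref{theta} gives
\[\sum q^{c_2(\cE)}=\sum_{j=2}^4\bigg(\frac{2\,\vartheta_j^5(\vartheta_j')^3}{q\prod_i(1-q^i)^{20}}\bigg)^{g-1}.\]
Multiplying by $q^{(g-1)/6}$ and applying Theorem \ref{A} yields \eqref{main}.

The term $j=2$ is $(1+52q+1258q^2+\cdots)^{g-1}$, with all coefficients positive. The other two terms come from even types, and are $O(q^{(g-1)/2})$. So there is a unique twistor line with $c_2\leq0$. It has $c_2=0$ and odd type. By semicontinuity $\cE$ is then trivial on a general ruling $\{x\}\times\bP^1$. The first derived pushforward of $\cE(-1)$ to $C$ is a torsion sheaf supported at the jumping rulings, and by Riemann--Roch its length is $c_2=0$. Hence $\cE$ is pulled back from $C$, and $D=\nabla-t\Phi$.\qed

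\begin{remark}
The genericity of $(L,\partial)$ cannot be dropped. The equations $\psi''=(t^2Q+U)\psi$, with $U$ a projective connection, give a $d$-dimensional family of twistor lines with the same spectral data and with $c_2=1-g$. The assumption $g\geq3$ is used in (G2). In genus two the squares form a divisor in $H^0(C,\omega^2)$, and we have not determined the count.
\end{remark}

\section{Construction of the Joyce structures}\label{eight}

In this section we allow $(C,Q)$ to vary and prove Theorem \ref{C}.

\subsection{Multi-valued Joyce structures}

As in \cite{B3}, we equip curves with a level structure and write $M$ for the space of pairs $(C,Q)$ with simple zeroes. The periods $z_i=Z(\gamma_i)$ are local co-ordinates on $M$, and the inverse of the intersection form gives a symplectic form $\frac12\sum\omega_{ij}\,dz_i\wedge dz_j$. The torus bundle $X^\#=T_M/(2\pi i)T_M^\bZ$ is the space of quadruples $(C,Q,L,\partial)$ modulo the free action of the 2-torsion line bundles on $C$. We fix the sign in this identification so that $\theta_i=-\log\xi(\gamma_i)$ are, up to constants, the linear co-ordinates on its fibres. Put $v(\partial/\partial z_i)=\partial/\partial\theta_i$.

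\begin{defn}
An $N$-valued Joyce structure on $M$ is an \'etale map $X\to X^\#$ of generic degree $N$, with a non-linear connection $h$ on $X\to M$, such that
\begin{itemize}
\item[(i)] $h+tv$ is flat and preserves the relative form $\frac12\sum\omega_{ij}\,d\theta_i\wedge d\theta_j$ for all $t\in\bC$;
\item[(ii)] the $\bC^*$ action $(z,\theta)\mapsto(cz,\theta)$ lifts to an action on $X$ preserving $h$.
\end{itemize}
\end{defn}

These are the axioms of \cite[Section 2.5]{B3}, imposed on an \'etale cover. The involution axiom is the case $c=-1$ of (ii). By \cite[Section 2.3]{B3} the manifold $X$ carries a complex hyperk\"ahler structure.

Take the reduced scheme of twistor lines with $c_2=k$, with $C$ varying, and divide by the 2-torsion line bundles. Let $X_k$ be the open subset on which the map to $X^\#$ is \'etale. By Theorem \ref{B} and generic smoothness, this map has generic degree $N_k$.

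\subsection{The pencil of connections}

Locally on $X_k$, monodromy defines holomorphic maps $\rho_t\colon X_k\to\cB$. Let $\Omega_t$ be the pullback of Goldman's symplectic form. It is closed, has rank at most $2d$, and is entire in $t$. We determine its dependence on $t$ by a Liouville argument of the kind used in \cite{GMN}.

Fix $\varphi$. Choose $\varphi$-positive loops $\gamma_1,\dots,\gamma_{2d}$ whose anti-invariant parts form a basis of $H_1(\Sigma,\bQ)^-$, and whose images in $C$ meet transversally. Put $\mathsf X_i=\log\tr\rho(p\gamma_i)$. Goldman's formula \cite{Gold} reads, up to normalisation,
\[\{\mathsf X_i,\mathsf X_j\}=\sum_{x\in p\gamma_i\cap p\gamma_j}\pm\Big(\frac{\tr(T_iT_j)}{\tr T_i\,\tr T_j}-\frac12\Big).\]
Here $T_i,T_j$ are the monodromies based at $x$, and the sign is that of the intersection.

Evaluate this at $\rho_t$, with $t$ large and $\arg t$ near $\varphi$. By Lemma \ref{wkb}, $T_i/\tr T_i$ is exponentially close to a rank one projector $\Pi_i$, which is within $O(t^{-1})$ of the eigenprojector of $\Phi$ for the sheet containing $\gamma_i$. For rank one projectors,
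\[\tr(\Pi\Pi')=1-\tfrac12\tr(\Pi-\Pi')^2.\]
So $\tr(\Pi_i\Pi_j)=1+O(t^{-2})$ if the two loops are on the same sheet at $x$. Otherwise, applying the identity to $\Pi_i$ and $1-\Pi_j$ gives $\tr(\Pi_i\Pi_j)=O(t^{-2})$. Hence
\[\{\mathsf X_i,\mathsf X_j\}=\tfrac12\,\gamma_i\cdot(\gamma_j-\sigma\gamma_j)+O(t^{-2}).\]
After rescaling Goldman's form by a constant, we get $\Omega_t=\frac12\sum(\omega_{ij}+O(t^{-2}))\,d\mathsf X_i\wedge d\mathsf X_j$.

The expansion \eqref{expansion} is locally uniform on $X_k$, so it can be differentiated. Finitely many sectors cover a neighbourhood of $t=\infty$, and Liouville's theorem gives
\begin{equation}\label{pencil}
\Omega_t=\tfrac12t^2\sum\omega_{ij}\,dz_i\wedge dz_j-t\sum\omega_{ij}\,dz_i\wedge d\theta_j+\Omega_0,
\end{equation}
where, modulo terms in $dz_i\wedge dz_j$,
\begin{equation}\label{zero}
\Omega_0\equiv\tfrac12\sum\omega_{ij}\,d\theta_i\wedge d\theta_j+\sum\omega_{ij}\,dz_i\wedge dZ_1(\gamma_j).
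\end{equation}

Thus $\Omega_t$ restricts to the given symplectic form on the fibres of $X_k\to M$. Its kernel is therefore a connection $h_t$, whose leaves are the fibres of $\rho_t$. Since $\Omega_t$ is closed, $h_t$ is flat and symplectic. Contracting \eqref{pencil} with vertical vectors shows that $h_t=h_0+tv$.

The substitution $t\mapsto ct$ acts on $X_k$. It covers $(z,\theta)\mapsto(cz,\theta)$ and fixes $\rho_0$, so it preserves $h=h_0$. We have constructed an $N_k$-valued Joyce structure. When $k=0$ the connection $h_t$ is given by isomonodromic deformation of $\nabla-t\Phi$, which is the definition used in \cite{B3}.

\subsection{Distinguishing the branches}

Fix a very general $(C,Q)$. Suppose that two local branches of $\bigsqcup_kX_k$, over a generic point of $J^\#$, have the same connection $h$. By \eqref{zero}, $h$ determines the vertical derivative of $Z_1$. So the difference $Z_1-Z_1'$ between the two branches is locally constant on $J^\#$.

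By Section \ref{ensec}, the restriction of $Z_1$ to a Zariski open subset of $\Sigma$ is represented by the rational 1-form \eqref{alpha}, computed in any rational frame along $t=\infty$. Thus $Z_1$ is an algebraic function with values in de Rham cohomology, defined over $k_0$. It follows that $Z_1-Z_1'$ is the class of a 1-form $\beta$ defined over $k_0$. This property of a pair of twistor lines does not depend on the choice of geometric generic point, so we can test it at the point used in Section \ref{seven}.

There we compute $\alpha$ in a frame for the extension $\cF$ over $V$. The rescaling of $D$ and $t$ shows that $\hbar^2\alpha$ has norm at most $1$. Its reduction is the coefficient of $t^{-1}$ in $\sqrt P$, namely $(QQ_2-Q_1^2)/2\lambda^3$. Now
\[\hbar^2(\alpha-\alpha'-\beta)=df\]
for some $f\in K(\Sigma)$. If $|f|>1$ then its leading coefficient in $\varpi$ has zero derivative, and can be subtracted. So we can assume $|f|\leq1$. Reducing, we find that the holomorphic form $(Q_2-Q_2')/2\lambda$ is exact, and hence $Q_2=Q_2'$.

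It remains to see that infinitely many $Q_2$ occur in classical solutions. A given $Q_2$ accounts for $O(r^m)$ solutions with $|n|\leq r$. By \eqref{degree}, the total number of such solutions is at least a positive multiple of $r^{m+2d}$ for large $r$. This completes the proof of Theorem \ref{C}.\qed

\end{document}
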